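\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\wdim}{Widim}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Edim}{Edim}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\mind}{mind}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\dist}{dist}

\title{An exact criterion for embedding into cubical shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the mean Euclidean dimension of a topological dynamical system, a number between the mean dimension and twice the mean dimension. We prove that a system with the marker property, for example an infinite minimal system, embeds in the shift on $([0,1]^D)^\Z$ if this number is smaller than $D$, and does not embed if it is larger than $D$. When the mean dimension is smaller than $2D/3$, we deduce that the only obstruction to embedding, outside the critical case, is of Borsuk--Ulam type.
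\end{abstract}

\maketitle

\section{Introduction}

By a dynamical system $(X,T)$ we mean a compact metrizable space $X$ with a homeomorphism $T$. A continuous function $f:X\to[0,1]^D$ gives an equivariant map
$$
I_f:X\to([0,1]^D)^\Z,\qquad I_f(x)=(f(T^tx))_{t\in\Z},
$$
into the \emph{cubical shift}. We say that $(X,T)$ \emph{embeds} in $([0,1]^D)^\Z$ if some $I_f$ is injective. The embedding problem asks for which systems this happens. It goes back to a question of Auslander on minimal systems \cite{Aus}, and it is one of the main sources of the theory of mean dimension, the invariant $\mdim(X,T)$ introduced by Gromov \cite{G}.

A system has the \emph{marker property} if for every $M\ge1$ there is an open set $U\subset X$ such that
$$
U\cap T^nU=\emptyset\quad(0<n<M),\qquad X=\bigcup_{n\in\Z}T^nU.
$$
Infinite minimal systems and their extensions have this property \cite{L99}. For such systems the relation between embedding and mean dimension is as follows.

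\begin{thm}[\cite{LW,GT}]\label{known}
Let $(X,T)$ have the marker property. If $\mdim(X,T)<D/2$, then $(X,T)$ embeds in $([0,1]^D)^\Z$. If it embeds in $([0,1]^D)^\Z$, then $\mdim(X,T)\le D$.
\end{thm}

The second assertion is due to Lindenstrauss and Weiss. The first was proved for extensions of infinite minimal systems by Lindenstrauss \cite{L99} with $D/36$ in place of $D/2$, and in the stated form by Gutman and Tsukamoto. It has been extended to $\Z^k$-actions \cite{GQT} and to a class of amenable group actions \cite{GL}. Without the marker property it is false \cite{DL}, but Shi \cite{Shi26} proved it for all systems with the dynamical dimension of Meyerovitch \cite{Mey} in place of mean dimension.

All these theorems stop at $D/2$, the limit of general position. Mean dimension can say no more, since Lindenstrauss and Tsukamoto \cite{LT} constructed a minimal system of mean dimension $D/2$ that does not embed in $([0,1]^D)^\Z$. To our knowledge no general embedding theorem is available in the range
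$$
D/2\le\mdim(X,T)\le D.
$$
So the least admissible $D$, called the minimal sampling rate in \cite{Mey}, has been known only up to a factor of two, even for minimal systems.

We remove this factor. Fix a metric $d$ on $X$ and put $d_N(x,x')=\max_{0\le t<N}d(T^tx,T^tx')$. Let $\Edim_\epsilon(X,d_N)$ be the least $m$ for which there is a continuous map $g:X\to\R^m$ whose fibres have $d_N$-diameter smaller than $\epsilon$. We define the \emph{mean Euclidean dimension} by
$$
\edim(X,T)=\lim_{\epsilon\to0}\lim_{N\to\infty}\frac{\Edim_\epsilon(X,d_N)}{N}.
$$
This is Gromov's definition with $\R^m$ in place of an $m$-dimensional polyhedron. It satisfies $\mdim\le\edim\le2\mdim$. The maps $g$ concern only finite orbit segments and finite precision. They are not equivariant, and those for different $\epsilon$ are unrelated. Our main result is the following.

\begin{thm}\label{main thm}
Let $(X,T)$ have the marker property and let $D\ge1$ be an integer.
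\begin{enumerate}
\item If $\edim(X,T)<D$, then $(X,T)$ embeds in $([0,1]^D)^\Z$.
\item If $\edim(X,T)>D$, then $(X,T)$ does not embed in $([0,1]^D)^\Z$.
\end{enumerate}
\end{thm}

Assertion (2) is elementary and is implicit in \cite{LT}. Assertion (1) contains the first part of Theorem \ref{known}, which we do not use. The theorem leaves the case $\edim(X,T)=D$ undecided, and in that case both outcomes occur (Section \ref{sec:remark}).

For compact spaces without dynamics, maps with arbitrarily small fibres do not yield an embedding. A solenoid has such maps to the plane but is not planar, and there are also polyhedral examples \cite{SS}. Theorem \ref{main thm} shows that in dynamics this difference costs an arbitrarily small rate.

\begin{cor}\label{main cor}
Let $(X,T)$ have the marker property.
\begin{enumerate}
\item Let $D_n$ be the least $D\ge1$ such that $(X,T^n)$ embeds in $([0,1]^D)^\Z$, with $D_n=\infty$ if there is none. Then $D_n/n\to\edim(X,T)$.
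\item If $(X,T)$ is an inverse limit of systems that embed in $([0,1]^D)^\Z$, then it embeds in $([0,1]^{D+1})^\Z$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) If $U$ is a marker set for $T$ and $nM$, then $U\cup TU\cup\dots\cup T^{n-1}U$ is one for $T^n$ and $M$. So $(X,T^n)$ has the marker property. By Theorem \ref{main thm} and Lemma \ref{lem:basic}(2),
$$
n\edim(X,T)\le D_n\le n\edim(X,T)+1.
$$

(2) Given $\epsilon>0$, the projection to a sufficiently late term of the inverse sequence has fibres of diameter smaller than $\epsilon$. Thus $\edim(X,T)\le D$ by Lemma \ref{lem:basic}(3), and Theorem \ref{main thm} applies with $D+1$.
\end{proof}

Theorem \ref{main thm} turns the embedding problem into a question of finite-dimensional topology, to which obstruction theory applies. Let $\Ind_\epsilon(X,d_N)$ be the least $m$ for which there is a continuous map $\Phi:X\times X\to\R^m$ such that
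$$
\Phi(x,x')=-\Phi(x',x),\qquad \Phi(x,x')\ne0\ \text{ if }d_N(x,x')\ge\epsilon.
$$
Define the \emph{mean index} $\mind(X,T)$ from $\Ind_\epsilon$ by the same double limit. It measures the Borsuk--Ulam obstruction, which is the one behind the example in \cite{LT}. Our second result is a dynamical form of the theorem of Haefliger \cite{Hae} and Weber \cite{Web}.

\begin{thm}\label{thm:HW}
Every dynamical system satisfies
$$
\mind(X,T)\le\edim(X,T)\le\max\Big\{\mind(X,T),\ \tfrac32\mdim(X,T)\Big\}.
$$
Consequently, if $(X,T)$ has the marker property and $\mdim(X,T)<2D/3$, then it embeds in $([0,1]^D)^\Z$ when $\mind(X,T)<D$ and does not embed when $\mind(X,T)>D$.
\end{thm}

For some natural systems one can go all the way to $D$.

\begin{cor}\label{cor:ex}
Let $(X,T)$ be an automorphism of a compact metrizable abelian group, or the full shift over a closed stably parallelizable manifold. If $\mdim(X,T)<D$, then every infinite minimal subsystem of $X$, and the product of $X$ with an irrational rotation, embed in $([0,1]^D)^\Z$.
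\end{cor}

For instance, the full shift over any closed orientable $3$-manifold, multiplied by an irrational rotation, embeds for $D=4$. Theorem \ref{known} requires $D=7$.

We now describe the proof of Theorem \ref{main thm}. The difficulty is to improve the resolution of a given signal by an arbitrarily small perturbation, without general position. Cut an orbit into blocks, and let $g_i\in\R^m$ be a fine description of the $i$-th block. On that block the old signal is close to a function $h(g_i)$. We replace it by
$$
h(g_i)+\eta\,g_{i+1},
$$
where $\eta$ is as small as we like. Anyone who knows $g_i$ can subtract the first term and read $g_{i+1}$. So one block, supplied separately, determines all the following ones. The blocks to be supplied are so rare that they fit in a side channel of negligible rate.

This step is a topological version of block Markov coding with successive cancellation \cite{CEG}, and we combine it with the erasure codes of Reed and Solomon \cite{RS}. The weights built from markers are a variant of those of Lindenstrauss \cite{L99}. Our starting point was Shi's construction of factors of small mean dimension \cite{Shi24}, from which we take the idea of recording data only near the boundaries of a dynamical tiling. The idea of carrying the tiling in a separate frequency band is due to Gutman and Tsukamoto \cite{GT}.

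\subsection*{Organization of the paper}
Section \ref{sec:pre} fixes notation and collects elementary properties. Sections \ref{sec:tiling}, \ref{sec:code} and \ref{sec:band} provide the tiling, the block code and the side channel. Theorem \ref{main thm} is proved in Section \ref{sec:embedding} and Theorem \ref{thm:HW} in Section \ref{sec:deleted}. Section \ref{sec:examples} computes examples and proves Corollary \ref{cor:ex}. Section \ref{sec:remark} contains remarks and open problems.

\section{Preliminary}\label{sec:pre}

All maps are continuous. We use the maximum norm $|\cdot|$ on $\R^m$, except when normalizing vectors to the sphere, and write $\|f\|=\sup|f|$. The notation $I_f$ is used for any map $f$ from $X$ to a Euclidean space.

\subsection{Mean dimension and mean Euclidean dimension}
A map $g$ on a compact metric space $(Z,\rho)$ is a \emph{$(\rho,\epsilon)$-embedding} if $g(z)=g(z')$ implies $\rho(z,z')<\epsilon$. The number $\wdim_\epsilon(Z,\rho)$ is the least dimension of a finite simplicial complex that receives a $(\rho,\epsilon)$-embedding from $Z$. It is also the least dimension of the nerve of a finite open cover by sets of diameter smaller than $\epsilon$. We have
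$$
\mdim(X,T)=\lim_{\epsilon\to0}\lim_{N\to\infty}\frac{\wdim_\epsilon(X,d_N)}{N}.
$$
See \cite{Coo} for these facts.

The sequences $\wdim_\epsilon(X,d_N)$, $\Edim_\epsilon(X,d_N)$ and $\Ind_\epsilon(X,d_N)$ are subadditive in $N$, as one sees by concatenating maps. They do not decrease as $\epsilon$ decreases. Hence the three double limits exist in $[0,\infty]$, and each inner limit is at most the double limit. By uniform continuity they do not depend on $d$.

\begin{lem}\label{lem:basic}
The following hold for every dynamical system.
\begin{enumerate}
\item $\mdim\le\edim\le2\mdim$ and $\mind\le\edim$.
\item The invariant $\edim$ does not increase on passing to a subsystem, it is subadditive under products, and $\edim(X,T^n)=n\edim(X,T)$ for $n\ge1$.
\item If for every $\epsilon>0$ there is $f:X\to\R^D$ such that $I_f$ is a $(d,\epsilon)$-embedding, then $\edim(X,T)\le D$.
\end{enumerate}
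\end{lem}

\begin{proof}
(1) A compact subset of $\R^m$ lies in an $m$-simplex, and a $k$-dimensional finite complex embeds in $\R^{2k+1}$. So $\wdim_\epsilon\le\Edim_\epsilon\le2\wdim_\epsilon+1$. Taking $\Phi(x,x')=g(x)-g(x')$ gives $\Ind_\epsilon\le\Edim_\epsilon$.

(2) Restrict or multiply the maps $g$. For $T^n$ use the metric $d_n$.

(3) By compactness there is $\ell$ such that $d(x,x')<\epsilon$ whenever $f(T^tx)=f(T^tx')$ for $|t|\le\ell$. Then $(f(T^tx))_{-\ell\le t<N+\ell}$ is a $(d_N,\epsilon)$-embedding into $\R^{D(N+2\ell)}$.
\end{proof}

Part (3) proves Theorem \ref{main thm}(2).

\subsection{Marker functions}
A subset of $\Z$ is \emph{$M$-separated} if distinct elements differ by at least $M$. A map $\xi:X\to\R^k$ is \emph{$M$-separated} if $\{t:\xi(T^tx)\ne0\}$ is $M$-separated for every $x$.

\begin{lem}\label{lem:marker}
Let $(X,T)$ have the marker property. For every $M$ there are an integer $L\ge1$ and an $M$-separated function $\phi:X\to[0,1]$ such that, for every $x$, any $L$ consecutive integers contain some $t$ with $\phi(T^tx)=1$.
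\end{lem}

\begin{proof}
Let $U$ be as in the marker property. By compactness, and after applying a power of $T$, we have $X=\bigcup_{0\le n<L}T^nU$ for some $L$. Shrinking this cover gives a closed set $F\subset U$ with $X=\bigcup_{0\le n<L}T^nF$. Take $\phi$ equal to $1$ on $F$ and to $0$ outside $U$.
\end{proof}

\section{Dynamical tiling}\label{sec:tiling}

Fix $\phi$ and $L$ as in Lemma \ref{lem:marker}. For $x\in X$ and $a\in\Z$ put
$$
e_x(a)=a+L\phi(T^ax).
$$
We call $a$ a \emph{marker} of $x$ if $\phi(T^ax)>0$. A marker claims the interval $[a,e_x(a)]$, and each time is assigned to the latest marker that claims it. The set of \emph{break points} is
$$
B(x)=\{a,\ e_x(a): a\text{ is a marker of }x\}\subset\R.
$$
It is locally finite, unbounded in both directions, and determined by $I_\phi(x)$. The next proposition is a continuous version of this assignment.

\begin{prop}\label{prop:tiling}
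There are maps $\omega_0,\dots,\omega_{L-1}:X\to[0,1]$ with sum $1$ and the following property. Let $s\le s'$ be integers with $[s,s'+1]\cap B(x)=\emptyset$. Then there is an integer $a<s$, depending only on $s$, $s'$ and $I_\phi(x)$, such that $s'-a<L$ and
$$
\omega_{t-a}(T^tx)=1\qquad\text{for all integers }s\le t\le s'.
$$
\end{prop}

\begin{proof}
Write $\langle u\rangle=\min\{1,\max\{0,u\}\}$. For $0\le n<L$ put
$$
\beta_n(x)=\big\langle L\phi(T^{-n}x)-n\big\rangle,\qquad
\omega_n=\beta_n\prod_{0\le i<n}(1-\beta_i).
$$
For each $x$ there is $0\le n<L$ with $\phi(T^{-n}x)=1$, and then $\beta_n(x)=1$. Hence
$$
\sum_n\omega_n=1-\prod_n(1-\beta_n)=1.
$$

Let $s\le t\le s'$. For $t-L<a\le t$ we have $\beta_{t-a}(T^tx)=\langle e_x(a)-t\rangle$, which is zero if $a$ is not a marker. If $a\le t$ is a marker, the hypothesis gives $a<s$, and either $e_x(a)<s$ or $e_x(a)>s'+1$. In the first case $\langle e_x(a)-t\rangle=0$. In the second case it equals $1$, and $s'-a<L$. The second case occurs because the $\omega_n$ have sum $1$. The largest marker $a<s$ with $e_x(a)>s'+1$ therefore has the required property.
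\end{proof}

\section{Successive cancellation}\label{sec:code}

The following lemma is the only place where the hypothesis on $\edim$ enters. It does not need the marker property. The parameter $q$ allows a small proportion of the signal to be overwritten later.

\begin{lem}\label{lem:key}
Let $q\ge5$ be an integer with $\edim(X,T)<D(1-4/q)$. Let $f:X\to\R^D$ and $\epsilon,\eta>0$. Then there are a positive multiple $N$ of $q$, an integer $m$, and maps
$$
g:X\to\R^m,\qquad C_0,\dots,C_{N-1}:X\to\R^D
$$
with the following properties.
\begin{enumerate}
\item The map $g$ is a $(d_N,\epsilon)$-embedding.
\item $|C_j(x)-f(T^jx)|<\eta$ for all $x$ and $j$.
\item If $g(x)=g(x')$ and $C_j(x)\ne C_j(x')$ for at most $4N/q$ indices $j$, then $g(T^Nx)=g(T^Nx')$.
\end{enumerate}
\end{lem}

\begin{proof}
Decrease $\epsilon$ so that $d(x,x')<\epsilon$ implies $|f(x)-f(x')|<\eta/2$. For a large multiple $N$ of $q$, the integer $m=DN(1-4/q)$ is at least $\Edim_\epsilon(X,d_N)$. So there is a $(d_N,\epsilon)$-embedding $g:X\to\R^m$.

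We first approximate $f\circ T^j$ by a function of $g$. For $y\in g(X)$ choose $x_y\in g^{-1}(y)$. The compact set
$$
\Big\{x:\max_{0\le j<N}|f(T^jx)-f(T^jx_y)|\ge\eta/2\Big\}
$$
misses $g^{-1}(y)$. Hence the complement $O_y$ of its image in $g(X)$ is an open neighbourhood of $y$. Take a finite partition of unity $(\lambda_y)$ on $g(X)$ subordinate to these sets, and put $h_j=\sum_y\lambda_y\,f(T^jx_y)$. Then
\begin{equation}\label{eq:h}
|h_j(g(x))-f(T^jx)|<\eta/2\qquad(x\in X,\ 0\le j<N).
\end{equation}

Next regard $v\in\R^m$ as a polynomial of degree less than $m$, and evaluate it at $DN$ distinct real numbers. Grouping the values gives linear maps $\Lambda_0,\dots,\Lambda_{N-1}:\R^m\to\R^D$. If $\Lambda_jv=0$ for at least $N-4N/q$ indices $j$, then the polynomial has at least $m$ roots, so $v=0$. Multiply the $\Lambda_j$ by a small positive constant so that $\|\Lambda_j\circ g\|<\eta/2$, and define
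$$
C_j(x)=h_j(g(x))+\Lambda_j\,g(T^Nx).
$$
Property (2) follows from \eqref{eq:h}. If $g(x)=g(x')$, then
$$
C_j(x)-C_j(x')=\Lambda_j\big(g(T^Nx)-g(T^Nx')\big),
$$
which gives (3).
\end{proof}

\section{Band-limited sequences}\label{sec:band}

For $\psi\in\ell^1(\Z)$ let $\widehat\psi(\theta)=\sum_n\psi(n)e^{-2\pi in\theta}$, where $|\theta|\le1/2$. Given a nonempty open interval $J\subset(0,1/2)$, a \emph{$J$-filter} is a nonzero real $\psi\in\ell^1(\Z)$ such that $\widehat\psi$ vanishes outside $J\cup(-J)$. Such filters exist: take for $\widehat\psi$ a smooth real even function. If $\psi$ and $\psi'$ are filters for disjoint intervals, then $\psi*\psi'=0$.

We need two elementary facts. The first is a crude sampling theorem.

\begin{lem}\label{lem:sampling}
For every $L\ge1$ there are $\alpha\in(0,1/4)$ and $\chi\in\ell^1(\Z)$ with the following properties.
\begin{enumerate}
\item $\chi*\psi=\psi$ for every $J$-filter $\psi$ with $J\subset(0,\alpha)$.
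\item If a bounded sequence $v$ satisfies $\chi*v=v$ and has a zero among any $L$ consecutive integers, then $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi_0$ be a real Schwartz function on $\R$ whose Fourier transform is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. Put $c=\int|\chi_0'|$, choose $\alpha\in(0,1/4)$ with $Lc\alpha<1$, and set $\chi(n)=\alpha\chi_0(\alpha n)$. By Poisson summation, $\widehat\chi=1$ on $[-\alpha,\alpha]$. This gives (1).

We have $\sum_n|\chi(n+1)-\chi(n)|\le c\alpha$. So $\chi*v=v$ implies $|v(t+1)-v(t)|\le c\alpha\|v\|$ for all $t$. Every integer is within distance $L$ of a zero of $v$. Thus $\|v\|\le Lc\alpha\|v\|$, and $v=0$.
\end{proof}

The second says that filtering loses nothing from a sufficiently sparse sequence.

\begin{lem}\label{lem:sparse}
Let $0\ne\psi\in\ell^1(\Z)$. For all sufficiently large $M$ the following holds. If $u,u'$ are bounded sequences with $M$-separated supports and $\psi*u=\psi*u'$, then $u=u'$.
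\end{lem}

\begin{proof}
Suppose this fails for arbitrarily large $M$. Scaling and translating $u-u'$, we obtain sequences $w_M$ with
$$
\psi*w_M=0,\qquad\|w_M\|=1,\qquad|w_M(0)|\ge1/2,
$$
and with at most two nonzero entries in $(-M/2,M/2)$. A subsequence converges pointwise to a nonzero sequence $w$ with at most two nonzero entries. Dominated convergence gives $\psi*w=0$, that is, $\widehat\psi\,\widehat w=0$. The trigonometric polynomial $\widehat w$ has finitely many zeros and $\widehat\psi$ is continuous. Hence $\psi=0$, a contradiction.
\end{proof}

\section{Embedding systems with marker property}\label{sec:embedding}

Throughout this section $(X,T)$ has the marker property and $\edim(X,T)<D$. Fix an integer $q\ge5$ with
$$
\edim(X,T)<D(1-4/q).
$$
Call a subset of $\Z$ \emph{sparse} if it has at most four elements among any $q$ consecutive integers. A pair of maps $f:X\to\R^D$, $\xi:X\to\R^k$ is an \emph{$\epsilon$-code} if $d(x,x')<\epsilon$ whenever
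\begin{equation}\label{eq:code}
I_\xi(x)=I_\xi(x')\quad\text{and}\quad\{t:f(T^tx)\ne f(T^tx')\}\text{ is sparse}.
\end{equation}

\begin{lem}\label{lem:open}
If $(f,\xi)$ is an $\epsilon$-code, then there is $r>0$ such that $(f',\xi)$ is an $\epsilon$-code whenever $\|f'-f\|\le r$.
\end{lem}

\begin{proof}
Otherwise there are maps $f_n\to f$ and pairs $(x_n,x_n')$ that satisfy \eqref{eq:code} for $f_n$ and have $d(x_n,x_n')\ge\epsilon$. We may assume that they converge to $(x,x')$. Then $I_\xi(x)=I_\xi(x')$ and $d(x,x')\ge\epsilon$. If $f(T^tx)\ne f(T^tx')$, then $f_n(T^tx_n)\ne f_n(T^tx_n')$ for large $n$. Sparseness is tested on finite sets, so $(x,x')$ satisfies \eqref{eq:code} for $f$. This is a contradiction.
\end{proof}

The main step is the next proposition. It matters that $k$ is chosen before $M$.

\begin{prop}\label{main prop}
For every $f:X\to\R^D$ and $\epsilon,\eta>0$ there is an integer $k\ge1$ with the following property. For every $M$ there is an $\epsilon$-code $(f',\xi)$ such that $\|f'-f\|<\eta$ and $\xi:X\to\R^k$ is $M$-separated.
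\end{prop}

\begin{proof}[Proof of Theorem \ref{main thm}(1), assuming Proposition \ref{main prop}]
Take a $q$-separated function $\phi_0$ and an integer $L_0$ from Lemma \ref{lem:marker}. Let $\alpha$ and $\chi$ be given by Lemma \ref{lem:sampling} for $L_0$, and put $J_n=(2^{-n}\alpha,2^{1-n}\alpha)$ for $n\ge1$.

\emph{Step 1: the main signal.}
Start with $f_0=0$ and $\eta_1=1$. Given $f_{n-1}$ and $\eta_n$, let $k_n$ be the integer supplied by Proposition \ref{main prop} for $f_{n-1}$, $1/n$ and $\eta_n$. Choose filters $\psi_{n,1},\dots,\psi_{n,k_n}$ for pairwise disjoint subintervals of $J_n$. Choose $M_n$ so large that Lemma \ref{lem:sparse} holds for each of the nonzero sequences $\psi_{n,i}*\psi_{n,i}$. The proposition now gives a $(1/n)$-code $(f_n,\xi_n)$ such that $\|f_n-f_{n-1}\|<\eta_n$ and
$$
\xi_n=(\xi_{n,1},\dots,\xi_{n,k_n})
$$
is $M_n$-separated. Take $r_n$ from Lemma \ref{lem:open} for this code, and put $\eta_{n+1}=\frac12\min\{r_n,\eta_n\}$.

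The maps $f_n$ converge uniformly to a map $f$ with $\|f-f_n\|\le r_n$. Hence
\begin{equation}\label{eq:all}
(f,\xi_n)\text{ is a $(1/n)$-code for every }n\ge1.
\end{equation}
Multiplying $f$ by a positive constant preserves \eqref{eq:all}, so we may assume $\|f\|\le1$.

\emph{Step 2: the side signal.}
Choose $\lambda_n>0$ with $\sum_{n,i}\lambda_n\|\psi_{n,i}\|_{\ell^1}\|\xi_{n,i}\|\le1$, and define $p:X\to[-1,1]$ by
$$
p(x)=\sum_{n,i}\lambda_n\sum_{j\in\Z}\psi_{n,i}(j)\,\xi_{n,i}(T^{-j}x).
$$
The series converges uniformly, so $p$ is continuous, and
\begin{equation}\label{eq:p}
I_p(x)=\sum_{n,i}\lambda_n\,\psi_{n,i}*I_{\xi_{n,i}}(x).
\end{equation}

\emph{Step 3: combining the signals.}
Write $f=(f^1,\dots,f^D)$ and put $\theta(x)=\min\{1,2\phi_0(T^{-1}x)\}$. Define $F=(F^1,f^2,\dots,f^D)$, where
$$
F^1=(1-\theta)f^1+\theta p+4\phi_0.
$$
The sum of the first two terms lies in $[-1,1]$. Thus $F$ takes values in $[-1,5]^D$, and
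\begin{equation}\label{eq:flag}
\phi_0(x)=1\ \Longrightarrow\ F^1(x)\ge3\ \Longrightarrow\ F^1(Tx)=p(Tx).
\end{equation}
For the second implication, note that $F^1(x)\ge3$ forces $\phi_0(x)\ge1/2$. Then $\theta(Tx)=1$, and $\phi_0(Tx)=0$ because $\phi_0$ is $q$-separated.

\emph{Step 4: injectivity.}
Suppose $I_F(x)=I_F(x')$. The set
$$
A=\{t:F^1(T^tx)\ge3\}=\{t:F^1(T^tx')\ge3\}
$$
meets any $L_0$ consecutive integers, by \eqref{eq:flag}. Again by \eqref{eq:flag}, the sequence $v=I_p(x)-I_p(x')$ vanishes on $A+1$. By \eqref{eq:p} and Lemma \ref{lem:sampling}(1) we have $\chi*v=v$. So $v=0$ by Lemma \ref{lem:sampling}(2).

Convolve $v$ with $\psi_{n,i}$. All terms of \eqref{eq:p} but one disappear, and we get
$$
\psi_{n,i}*\psi_{n,i}*I_{\xi_{n,i}}(x)=\psi_{n,i}*\psi_{n,i}*I_{\xi_{n,i}}(x').
$$
The choice of $M_n$ gives $I_{\xi_n}(x)=I_{\xi_n}(x')$ for every $n$.

Finally, $F(T^tx)=f(T^tx)$ unless $\phi_0(T^tx)>0$ or $\phi_0(T^{t-1}x)>0$, and the same holds for $x'$. Hence $\{t:f(T^tx)\ne f(T^tx')\}$ lies in a union of four $q$-separated sets, and is sparse. By \eqref{eq:all}, $d(x,x')<1/n$ for all $n$. So $I_F$ is injective, and an affine change identifies $[-1,5]^D$ with $[0,1]^D$.
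\end{proof}

\begin{proof}[Proof of Proposition \ref{main prop}]
Take $N$, $m$, $g$ and $C_0,\dots,C_{N-1}$ from Lemma \ref{lem:key}, and put
$$
R=N+1,\qquad k=1+4Rm.
$$
Given $M$, take $\phi$ and $L$ from Lemma \ref{lem:marker}, and the weights $\omega_n$ from Proposition \ref{prop:tiling}.

We first define $f'$. For $n=iN+j$ with $i\ge0$ and $0\le j<N$, let $c_n(x)=C_j(T^{iN}x)$. Thus $(c_n(x))_{n\ge0}$ is the block code started at $x$, and $|c_n(x)-f(T^nx)|<\eta$. Put
$$
f'(x)=\sum_{n=0}^{L-1}\omega_n(x)\,c_n(T^{-n}x).
$$
This is a convex combination of points within $\eta$ of $f(x)$, so $\|f'-f\|<\eta$.

Next we define $\xi$. For $b\in\R$ and $0\le r<2R$ put
$$
G_r(x,b)=\sum_{t\equiv r\bmod 2R}\max\{0,R-|t-b|\}\;g(T^tx).
$$
This is continuous in $(x,b)$. The open interval $(b-R,b+R)$ contains at most one integer from each residue class. So if $b$ is known, the vector $G(x,b)=(G_r(x,b))_r\in\R^{2Rm}$ determines $g(T^tx)$ for all integers $t$ with $|t-b|<R$. Set
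$$
\xi(x)=\phi(x)\cdot\big(1,\ G(x,0),\ G(x,L\phi(x))\big)\in\R^k.
$$
This map is $M$-separated because $\phi$ is.

It remains to show that $(f',\xi)$ is an $\epsilon$-code. Let $x,x'$ satisfy \eqref{eq:code} for $f'$ and $\xi$. The first coordinate of $\xi$ shows that $I_\phi(x)=I_\phi(x')$. So $x$ and $x'$ have the same markers and the same set $B$ of break points. At a marker we may divide $\xi$ by the common positive value of $\phi$. The other coordinates then give
\begin{equation}\label{eq:record}
g(T^tx)=g(T^tx')\qquad\text{for all }t\in\Z\text{ with }\dist(t,B)<R.
\end{equation}
If $\dist(0,B)<R$, then $g(x)=g(x')$, and $d(x,x')<\epsilon$ by Lemma \ref{lem:key}(1).

Suppose instead that $\dist(0,B)\ge R$. Let $b\le-R$ be the largest negative break point, and let $s=\lfloor b\rfloor+1$. The interval $[s,1]$ misses $B$. By Proposition \ref{prop:tiling} there is one integer $a<s$ such that
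\begin{equation}\label{eq:owner}
f'(T^ty)=c_{t-a}(T^ay)\qquad\text{for }s\le t\le0,\ y\in\{x,x'\}.
\end{equation}
Let $t_0$ be the least integer with $t_0\ge s$ and $t_0\equiv a\bmod N$, and put $t_i=t_0+iN$. We have $b<t_0\le b+N<0$. We claim that
\begin{equation}\label{eq:induct}
g(T^{t_i}x)=g(T^{t_i}x')\qquad\text{whenever }i\ge0\text{ and }t_i\le0.
\end{equation}
For $i=0$ this is a case of \eqref{eq:record}. Suppose it holds for $i$, and that $t_{i+1}\le0$. By \eqref{eq:owner},
$$
f'(T^{t_i+j}y)=C_j(T^{t_i}y)\qquad(0\le j<N,\ y\in\{x,x'\}).
$$
A sparse set has at most $4N/q$ elements in $[t_i,t_{i+1})$. So Lemma \ref{lem:key}(3) gives \eqref{eq:induct} for $i+1$, and the claim follows.

The largest $t_i\le0$ satisfies $t_i>-N$. For this $t_i$, \eqref{eq:induct} and Lemma \ref{lem:key}(1) give
$$
d(x,x')\le d_N(T^{t_i}x,T^{t_i}x')<\epsilon.\qedhere
$$
\end{proof}

\section{Deleted products}\label{sec:deleted}

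In this section we prove Theorem \ref{thm:HW}. We need a form of Weber's theorem \cite{Web} in which only some pairs of simplices are required to stay apart. Statements of this kind are known; see Skopenkov's disjunction theorem \cite{Sko}. We include a short proof through complements and duality.

We use three standard facts of homotopy theory. A map is $n$-connected if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. Write $Q=\Omega^\infty\Sigma^\infty$.
\begin{itemize}
\item[(a)] If $Y$ is a $c$-connected space with $c\ge0$, then $Y\to QY$ is $(2c+1)$-connected (Freudenthal).
\item[(b)] If $P$ is a polyhedron of dimension at most $k$, then $\Map(P,\cdot)$ lowers the connectivity of a space or map by at most $k$.
\item[(c)] If $P\subset\R^m$ is a compact polyhedron and $Y=\R^m\setminus P$, then $(y,z)\mapsto(y-z)/|y-z|\in S^{m-1}$ is a Spanier--Whitehead duality between $Y$, based near infinity, and $P$ with a disjoint base point \cite{SW}. In particular it induces a weak equivalence $QY\to\Map(P,QS^{m-1})$.
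\end{itemize}

\begin{lem}\label{lem:complement}
Let $k\ge1$ and $2m\ge3k+3$. Let $A$ be a finite complex of dimension at most $k$, and let $F:A\to\R^m$ be linear on simplices, with vertices in general position. Then the map
$$
\kappa:\R^m\setminus F(A)\to\Map(A,S^{m-1}),\qquad\kappa(y)(z)=\frac{y-F(z)}{|y-F(z)|},
$$
is $k$-connected.
\end{lem}

\begin{proof}
Put $P=F(A)$ and $Y=\R^m\setminus P$. The map $\kappa$ is the composite
$$
Y\xrightarrow{\ \kappa_P\ }\Map(P,S^{m-1})\xrightarrow{\ F^*\ }\Map(A,S^{m-1}).
$$
We show that both maps are $k$-connected.

By general position $Y$ is $(m-k-2)$-connected. By (a) and (c), the composite of $\kappa_P$ with the stabilization map
$$
\Map(P,S^{m-1})\to\Map(P,QS^{m-1})
$$
is $(2m-2k-3)$-connected. By (a) and (b), the stabilization map is $(2m-k-3)$-connected. Since $k\ge1$, it follows that $\kappa_P$ is $(2m-2k-3)$-connected, and $2m-2k-3\ge k$.

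Let $A_0\subset A$ be the closure of the set of points that have the same image as another point of $A$. It is a subpolyhedron of dimension at most $2k-m$, and $P$ is obtained by gluing $A$ to $F(A_0)$ along $F|_{A_0}$. Hence $F^*$ is the base change of
$$
\Map(F(A_0),S^{m-1})\to\Map(A_0,S^{m-1})
$$
along the fibration $\Map(A,S^{m-1})\to\Map(A_0,S^{m-1})$. By (b), both spaces in the last display are $(2m-2k-2)$-connected. So $F^*$ is $(2m-2k-2)$-connected, and $2m-2k-2\ge k$.
\end{proof}

\begin{lem}\label{lem:disjunction}
Let $k\ge1$ and $2m\ge3k+3$, and let $K$ be a finite complex of dimension at most $k$. Let $\DD$ be a symmetric set of pairs of disjoint simplices of $K$, closed under passing to faces, and put $|\DD|=\bigcup_{(\tau,\tau')\in\DD}\tau\times\tau'$. If there is an antisymmetric map $\Psi:|\DD|\to S^{m-1}$, then there is $F:K\to\R^m$ with $F(z)\ne F(z')$ for all $(z,z')\in|\DD|$.
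\end{lem}

\begin{proof}
We add the simplices of $K$ one at a time, faces first. On the union $K'$ of those already added, we maintain a map $F$ with $F(z)\ne F(z')$ on $|\DD|\cap(K'\times K')$. On the same set we maintain an antisymmetric homotopy
$$
\text{from}\quad\frac{F(z)-F(z')}{|F(z)-F(z')|}\quad\text{to}\quad\Psi(z,z').
$$
Both conditions survive small perturbations of $F$. So we may assume that $F$ is linear on the simplices of a subdivision of $K'$, with vertices in general position.

Let $\tau$ be the next simplex, and let $A$ be the union of the simplices $\tau'\subset K'$ with $(\tau,\tau')\in\DD$. Since $\partial\tau\times A\subset|\DD|$, the map $F$ sends $\partial\tau$ into $\R^m\setminus F(A)$. The restriction of $\Psi$ to $\tau\times A$ is a map $\tau\to\Map(A,S^{m-1})$. Our homotopy joins its restriction to $\partial\tau$ with $\kappa\circ F|_{\partial\tau}$.

By Lemma \ref{lem:complement}, $\kappa$ is $k$-connected. As $\dim\tau\le k$, the map $F|_{\partial\tau}$ extends to a map $\tau\to\R^m\setminus F(A)$, and the homotopy extends over $\tau\times A$. This set is disjoint from $A\times\tau$, so we extend the homotopy to $A\times\tau$ by antisymmetry. These two sets contain all the new pairs, which completes the induction.
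\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HW}]
The first inequality is in Lemma \ref{lem:basic}. The last assertion follows from the two inequalities and Theorem \ref{main thm}. For the second inequality we may assume that its right side is finite. Fix a larger number $\gamma$, and fix $\epsilon>0$.

Choose $N$, an integer $m\le\gamma N$, and an antisymmetric map $\Phi:X\times X\to\R^m$ that does not vanish where $d_N\ge\epsilon$. After scaling, $|\Phi|\ge2$ there. Choose $0<\delta<\epsilon$ such that
$$
d_N(x,y)<\delta,\ \ d_N(x',y')<\delta\quad\Longrightarrow\quad|\Phi(x,x')-\Phi(y,y')|<1.
$$
For $n\ge1$ define
$$
\Phi_n(x,x')=\big(\Phi(T^{iN}x,T^{iN}x')\big)_{0\le i<n}\in\R^{mn}.
$$
Then $|\Phi_n|\ge2$ where $d_{nN}\ge\epsilon$. The implication above also holds for $\Phi_n$ and $d_{nN}$, with the same $\delta$.

Put $m'=\lceil\gamma nN\rceil\ge mn$. Since $\mdim(X,T)<2\gamma/3$, for large $n$ there is a finite open cover $\mathcal U$ of $X$, by nonempty sets of $d_{nN}$-diameter smaller than $\delta$, whose nerve $K$ has dimension at most $k$, where $k\ge1$ and $3k+3\le2m'$. Choose a point $x_U\in U$ for each $U\in\mathcal U$. In barycentric coordinates define the antisymmetric map
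$$
\Psi\Big(\sum_Us_UU,\ \sum_Vt_VV\Big)=\sum_{U,V}s_Ut_V\,\Phi_n(x_U,x_V)\in\R^{mn}\subset\R^{m'}.
$$

Let $\DD$ consist of the pairs $(\tau,\tau')$ of simplices for which there are points
$$
x\in\bigcap_{U\in\tau}U,\qquad x'\in\bigcap_{V\in\tau'}V,\qquad d_{nN}(x,x')\ge\epsilon.
$$
This set is symmetric and closed under passing to faces. The simplices in each pair are disjoint because $\delta<\epsilon$. On $\tau\times\tau'$ the map $\Psi$ is within distance $1$ of $\Phi_n(x,x')$, so it does not vanish. Normalize $\Psi$ on $|\DD|$ and apply Lemma \ref{lem:disjunction} to obtain $F:K\to\R^{m'}$.

Let $\pi:X\to K$ be given by a partition of unity subordinate to $\mathcal U$. If $d_{nN}(x,x')\ge\epsilon$, then $(\pi(x),\pi(x'))\in|\DD|$. So $F\circ\pi$ is a $(d_{nN},\epsilon)$-embedding, and
$$
\Edim_\epsilon(X,d_{nN})\le\lceil\gamma nN\rceil.
$$
Dividing by $nN$, and letting $n\to\infty$ and then $\epsilon\to0$, we get $\edim(X,T)\le\gamma$.
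\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Algebraic systems}

\begin{prop}\label{prop:alg}
If $T$ is an automorphism of a compact metrizable abelian group $X$, then $\edim(X,T)=\mdim(X,T)$.
\end{prop}

\begin{proof}
For a finite set $S$ of characters of $X$, let $k_N(S)$ be the rank of the group generated by the characters $a\circ T^t$ with $a\in S$ and $0\le t<N$. Li and Liang \cite{LL} proved that mean dimension equals mean rank, that is,
$$
\mdim(X,T)=\sup_S\lim_{N\to\infty}\frac{k_N(S)}{N}.
$$
Given $\epsilon>0$, choose $S$ so that $(a)_{a\in S}$ is a $(d,\epsilon)$-embedding into a torus. Then $(a\circ T^t)_{a\in S,\,0\le t<N}$ is a $(d_N,\epsilon)$-embedding. Its image is a closed subgroup of a torus, of dimension $k_N(S)$. It is therefore a finite disjoint union of tori of that dimension, and it embeds in $\R^{k_N(S)+1}$. Thus $\edim\le\mdim$. The reverse inequality is in Lemma \ref{lem:basic}.
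\end{proof}

\subsection{Full shifts over manifolds}
Let $W$ be a closed connected smooth manifold of dimension $k\ge1$, with a Riemannian distance $\rho$. Let $\sigma$ be the shift on $W^\Z$, with the metric $d(x,y)=\sup_t2^{-|t|}\rho(x_t,y_t)$. It is well known that $\mdim(W^\Z,\sigma)=k$; see \cite{Coo}.

\begin{prop}\label{prop:manifold}
The following hold.
\begin{enumerate}
\item If $W^n$ immerses in $\R^m$, then $\edim(W^\Z,\sigma)\le m/n$.
\item If $j$ is the largest index for which the dual Stiefel--Whitney class $\bar w_j(W)$ is nonzero, then $\mind(W^\Z,\sigma)\ge k+j$.
\end{enumerate}
In particular, $\edim(W^\Z,\sigma)=k$ if $W$ is stably parallelizable, and $\edim(W^\Z,\sigma)=2k-1$ if $W=\R P^k$ and $k\ge2$ is a power of two.
\end{prop}

\begin{proof}
(1) Let $\iota:W^n\to\R^m$ be an immersion, and let $e:W^n\to\R^c$ be an embedding with $\|e\|\le1$. By local injectivity and compactness there is $r>0$ such that $|e(z)-e(z')|\ge r$ whenever $z\ne z'$ and $\iota(z)=\iota(z')$. Choose $0<\lambda<\min\{1/2,r/4\}$, and consider
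$$
(z_1,\dots,z_l)\longmapsto\Big(\iota(z_1),\dots,\iota(z_l),\ \sum_{i=1}^l\lambda^ie(z_i)\Big).
$$
If two tuples with the same image first differed at the index $i$, we would have $r\lambda^i\le2\sum_{i'>i}\lambda^{i'}\le4\lambda^{i+1}$, which is false. So $W^{nl}$ embeds in $\R^{ml+c}$ for every $l$.

For each $\epsilon$ there is $\ell$ such that the projection to the coordinates $-\ell\le t<N+\ell$ is a $(d_N,\epsilon)$-embedding for all $N$. This proves (1).

(2) Let $\epsilon$ be less than half the injectivity radius, and let $m=\Ind_\epsilon(W^\Z,d_N)$, realized by $\Phi$. Regard $W^N$ as a subset of $W^\Z$ by fixing the coordinates outside $[0,N)$. For a tangent vector $v=(v_0,\dots,v_{N-1})$ of $W^N$ whose longest component has length $\epsilon$, we have $d_N(\exp v,\exp(-v))\ge\epsilon$. So $v\mapsto\Phi(\exp v,\exp(-v))$ is an odd, nowhere zero map on the tangent sphere bundle.

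Let $u$ be the first Stiefel--Whitney class of the tautological line bundle over the projectivized tangent bundle. The odd map is a nowhere zero section of the sum of $m$ copies of this line bundle, so $u^m=0$. On the other hand, integration of $u^{kN-1+jN}$ along the fibre gives
$$
\bar w_{jN}(W^N)=\bar w_j(W)\times\dots\times\bar w_j(W)\ne0.
$$
Hence $m\ge(k+j)N$.

If $W$ is stably parallelizable, then so is $W^n$, and $W^n$ immerses in $\R^{kn+1}$ by Hirsch's theorem \cite{Hir}. So (1) gives $\edim\le k$, and Lemma \ref{lem:basic} gives equality. If $k\ge2$ is a power of two, then $\bar w_{k-1}(\R P^k)\ne0$ and $\R P^k$ immerses in $\R^{2k-1}$; see \cite[\S4]{MS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
By Propositions \ref{prop:alg} and \ref{prop:manifold}, $\edim(X,T)=\mdim(X,T)<D$. An irrational rotation has $\edim=0$. By Lemma \ref{lem:basic}(2), the systems in the statement have $\edim<D$. They have the marker property, so Theorem \ref{main thm} applies.
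\end{proof}

\section{Remarks and problems}\label{sec:remark}

The marker property cannot be removed from Theorem \ref{main thm}, even for systems without periodic points. The free isometric system of Dranishnikov and Levin \cite{DL} has mean dimension zero, hence $\edim=0$, and embeds in no cubical shift.

The strict inequalities are also needed. The minimal system of \cite{LT} has mean dimension $D/2$, so $\edim\le D$. It does not embed in $([0,1]^D)^\Z$, so $\edim=D$ by Theorem \ref{main thm}. In the other direction, $[0,1]^\Z$ contains a minimal subsystem of mean dimension $1$ \cite{JQ}. This system has $\edim=1$ and embeds for $D=1$.

\begin{prob}
Which systems with the marker property and $\edim(X,T)=D$ embed in $([0,1]^D)^\Z$?
\end{prob}

We do not know whether the constant $3/2$ in Theorem \ref{thm:HW} is optimal. There are further necessary conditions for embedding. For each prime $p$, a $(d_N,\epsilon)$-embedding into $\R^m$ gives a $\Z/p\Z$-equivariant map from the space of $p$-tuples of $d_N$-diameter at least $\epsilon$ to a free sphere of dimension $(p-1)m-1$. The mean index corresponds to $p=2$.

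\begin{prob}
Is $\edim(X,T)$ always determined by equivariant obstructions on spaces of tuples of orbit segments?
\end{prob}

The definition of $\edim$ makes sense for actions of countable amenable groups, and Lemma \ref{lem:key} only needs the blocks to be arranged in long chains. Our tiling and side channel, however, use the group $\Z$.

\begin{prob}
Does Theorem \ref{main thm} hold for free actions of amenable groups with the uniform Rokhlin property and comparison, the class treated in \cite{GL}?
\end{prob}

\begin{thebibliography}{GQT19}

\bibitem[Aus88]{Aus} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

\bibitem[Coo15]{Coo} M. Coornaert, \emph{Topological dimension and dynamical systems}, Springer, 2015.

\bibitem[CEG79]{CEG} T. Cover and A. El Gamal, \emph{Capacity theorems for the relay channel}, IEEE Trans. Inform. Theory 25 (1979), 572--584.

\bibitem[DL25]{DL} A. Dranishnikov and M. Levin, \emph{A free $\Z$-action by isometries on a compact metric space which is not embeddable into a cubical shift}, arXiv:2508.14628.

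\bibitem[Gro99]{G} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps: I}, Math. Phys. Anal. Geom. 2 (1999), 323--415.

\bibitem[GL26]{GL} Y. Gutman and C. Liu, \emph{Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison}, arXiv:2609.31735.

\bibitem[GQT19]{GQT} Y. Gutman, Y. Qiao and M. Tsukamoto, \emph{Application of signal analysis to the embedding problem of $\Z^k$-actions}, Geom. Funct. Anal. 29 (2019), 1440--1502.

\bibitem[GT20]{GT} Y. Gutman and M. Tsukamoto, \emph{Embedding minimal dynamical systems into Hilbert cubes}, Invent. Math. 221 (2020), 113--166.

\bibitem[Hae63]{Hae} A. Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63), 155--176.

\bibitem[Hir59]{Hir} M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

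\bibitem[JQ21]{JQ} L. Jin and Y. Qiao, \emph{The Hilbert cube contains a minimal subshift of full mean dimension}, arXiv preprint, 2021.

\bibitem[LL18]{LL} H. Li and B. Liang, \emph{Mean dimension, mean rank, and von Neumann--L\"uck rank}, J. Reine Angew. Math. 739 (2018), 207--240.

\bibitem[Lin99]{L99} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. 89 (1999), 227--262.

\bibitem[LT14]{LT} E. Lindenstrauss and M. Tsukamoto, \emph{Mean dimension and an embedding problem: an example}, Israel J. Math. 199 (2014), 573--584.

\bibitem[LW00]{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. 115 (2000), 1--24.

\bibitem[Mey26]{Mey} T. Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.

\bibitem[MS74]{MS} J. Milnor and J. Stasheff, \emph{Characteristic classes}, Princeton University Press, 1974.

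\bibitem[RS60]{RS} I. Reed and G. Solomon, \emph{Polynomial codes over certain finite fields}, J. Soc. Indust. Appl. Math. 8 (1960), 300--304.

\bibitem[SS92]{SS} J. Segal and S. Spie\.z, \emph{Quasi embeddings and embeddings of polyhedra in $\R^m$}, Topology Appl. 45 (1992), 275--282.

\bibitem[Shi24]{Shi24} R. Shi, \emph{Lowering mean topological dimension}, arXiv:2411.10749.

\bibitem[Shi26]{Shi26} R. Shi, \emph{A sharp embedding theorem for topological dynamical systems}, arXiv:2609.05664.

\bibitem[Sko02]{Sko} A. Skopenkov, \emph{On the Haefliger--Hirsch--Wu invariants for embeddings and immersions}, Comment. Math. Helv. 77 (2002), 78--124.

\bibitem[SW55]{SW} E. Spanier and J. H. C. Whitehead, \emph{Duality in homotopy theory}, Mathematika 2 (1955), 56--80.

\bibitem[Web67]{Web} C. Weber, \emph{Plongements de poly\`edres dans le domaine m\'etastable}, Comment. Math. Helv. 42 (1967), 1--27.

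\end{thebibliography}

\end{document}
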